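\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\usepackage[a4paper, hmargin={3cm,3cm}, centering]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bh}{\mathbf{h}}

\begin{document}

\title{Pointwise multiple averages beyond sublinear growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiple ergodic averages with iterates $[n^{c_1}],\ldots,[n^{c_d}]$ converge pointwise for arbitrary, not necessarily commuting, transformations when the exponents are distinct and at most $1$. They can diverge once two exponents are at least $1$. We show that for any given transformations they converge almost everywhere, to the product of the conditional expectations, for all positive exponents outside a thin set. When one parameter varies, thin means of Hausdorff dimension zero. The same holds for the iterates $[\theta_1a_1(n)],\ldots,[\theta_da_d(n)]$ outside a thin set of dilations, where the $a_i$ are polynomials or Hardy field functions of positive polynomial order, not necessarily distinct. Both results also hold along the primes. We determine the exponents that are never exceptional, and show that the exceptional set can be residual.
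\end{abstract}

\maketitle

\section{Introduction and main results}\label{se:1}

Let $T_1,\ldots,T_d$ be measure preserving transformations of a probability space $(X,\mu)$, and let $f_1,\ldots,f_d\in L^\infty(\mu)$. Since Furstenberg's proof of Szemer\'edi's theorem \cite{Fu}, much work has gone into deciding when the \emph{multiple ergodic averages}
\begin{equation}\label{E:central}
\frac1N\sum_{n=1}^N f_1\big(T_1^{[a_1(n)]}x\big)\cdots f_d\big(T_d^{[a_d(n)]}x\big)
\end{equation}
converge. Here $[\cdot]$ is the integer part.

For integer polynomials $a_i$, mean convergence holds whenever the $T_i$ generate a nilpotent group. This is Walsh's theorem \cite{Wa}, which followed \cite{HK,Tao} and other works. It fails for solvable groups \cite{BL}.

The pointwise version of Walsh's theorem is the Furstenberg--Bergelson--Leibman conjecture. Bourgain treated one polynomial iterate \cite{Bo89}, and two linear iterates of one transformation \cite{Bo90}. After the bilinear theorem of Krause, Mirek and Tao \cite{KMT}, the case of commuting transformations and polynomials of distinct degrees was settled by Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. The preprint \cite{OAI} treats the iterates $n,2n,\ldots,dn$ of a mixing transformation. We refer to \cite{KKS} for the nilpotent setting.

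Much less can be expected when there is no relation between the transformations. For sublinear $a_i$ of different growth, Frantzikinakis \cite{F10} proved mean convergence, and Donoso, Koutsogiannis and Sun \cite{DKS} proved pointwise convergence. Their results cover $a_i(n)=n^{c_i}$ with $0<c_d<\cdots<c_1\le1$. In continuous time, different growth rates suffice even without sublinearity \cite{F23}. In discrete time this is false: any two injective sequences of iterates admit a counterexample \cite[Section~4]{FLW}. A zero entropy assumption restores mean convergence for the pair $n,n^2$ \cite{FH}, but not for two nonlinear polynomials \cite{KS}.

\medskip

In these counterexamples the transformations are built to fit the iterates. We show that given transformations can fit only very few iterates. Outside a small set of parameters, the conclusion of \cite{DKS} requires neither sublinearity nor different growth.

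A \emph{Frostman measure} is a Borel probability measure $\sigma$ on $(0,\infty)$ such that $\sigma(I)\le A|I|^\gamma$ for some $A,\gamma>0$ and all intervals $I$. We call a Borel set $E\subseteq(0,\infty)^d$ \emph{thin} if
\[(\sigma_1\times\cdots\times\sigma_d)(E)=0\quad\text{for all Frostman measures }\sigma_1,\ldots,\sigma_d.\]
Thin sets are Lebesgue null, and countable unions of thin sets are thin. By Frostman's lemma \cite[Theorem~8.8]{Ma}, a Borel subset of $(0,\infty)$ is thin if and only if it has Hausdorff dimension zero.

\begin{theorem}\label{T:exponents}
Let $(X_i,\mu_i,T_i)$, $1\le i\le d$, be measure preserving systems and let $\nu$ be any coupling of the spaces $(X_i,\mu_i)$. There is a thin set $E\subseteq(0,\infty)^d$ such that, for all $(c_1,\ldots,c_d)\notin E$ and all $f_i\in L^\infty(\mu_i)$,
\[\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{i=1}^d f_i\big(T_i^{[n^{c_i}]}x_i\big)=\prod_{i=1}^d\E(f_i|\I(T_i))(x_i)\]
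for $\nu$-a.e.\ $(x_1,\ldots,x_d)$.
\end{theorem}

The diagonal coupling gives the averages \eqref{E:central}. For the next result we use a class $\PP$ of functions, defined in \S~\ref{se:2}. It contains every eventually positive Hardy field function with $t^\varepsilon\ll a(t)\ll t^C$ for some $\varepsilon,C>0$. In particular it contains all nonconstant real polynomials with positive leading coefficient.

\begin{theorem}\label{T:dilations}
Let $(X_i,\mu_i,T_i)$ and $\nu$ be as above, $a_i\in\PP$ and $f_i\in L^\infty(\mu_i)$. There is a thin set $E\subseteq(0,\infty)^d$ such that, for all $(\theta_1,\ldots,\theta_d)\notin E$,
\[\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{i=1}^d f_i\big(T_i^{[\theta_ia_i(n)]}x_i\big)=\prod_{i=1}^d\E(f_i|\I(T_i))(x_i)\]
for $\nu$-a.e.\ $(x_1,\ldots,x_d)$.
\end{theorem}

\begin{remark*}
The $a_i$ may be linearly dependent, or all equal. For fixed functions $f_i$, both theorems remain true with $n$ replaced by the $n$-th prime; this is proved in \S~\ref{se:5}.
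\end{remark*}

Pugh and Shub \cite{PS} showed that all but countably many elements of an ergodic flow are ergodic. The following is a counterpart for pointwise joint ergodicity.

\begin{corollary}\label{C:flows}
Let $(U_1^t),\ldots,(U_d^t)$ be arbitrary measurable measure preserving flows on $(X,\mu)$, and let $p_1,\ldots,p_d\in\Z[t]$ be nonconstant. For all $(\theta_1,\ldots,\theta_d)$ outside a thin set, the transformations $T_i=U_i^{\theta_i}$ satisfy
\[\lim_{N\to\infty}\frac1N\sum_{n=1}^N\prod_{i=1}^df_i\big(T_i^{p_i(n)}x\big)=\prod_{i=1}^d\E(f_i|\I(U_i))(x)\]
for all $f_i\in L^\infty(\mu)$ and $\mu$-a.e.\ $x$.
\end{corollary}

\subsection{One iterate decouples from all the others}
These results come from a statement about one transformation, in which the remaining factors appear as an arbitrary weight. By a \emph{family} $(a_\theta)_{\theta>0}$ we mean either $a_\theta(t)=t^\theta$, or $a_\theta(t)=\theta a(t)$ with $a\in\PP$. A sequence $(w_n)$ is \emph{admissible} if $|w_n|\ll\log(n+1)$ and
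\[\sum_{n\in I}|w_n|\ll|I|\quad\text{for all $N$ and all intervals $I\subseteq[N,2N)$ with $|I|\ge\sqrt N$.}\]
Bounded sequences are admissible.

\begin{theorem}\label{T:single}
Let $(X,\mu,T)$ be a measure preserving system, $f\in L^\infty(\mu)$ with $\E(f|\I(T))=0$, $(a_\theta)$ a family, and $\sigma$ a Frostman measure. There is a set $X'$ of full measure such that, for every $x\in X'$ and every admissible $(w_n)$,
\[\lim_{N\to\infty}\frac1N\sum_{n=1}^Nw_n\,f\big(T^{[a_\theta(n)]}x\big)=0\quad\text{for $\sigma$-a.e.\ }\theta.\]
\end{theorem}

Since the weight is arbitrary, one of the iterates may be kept fixed. For example:

\begin{corollary}\label{C:two}
Let $S,T$ be arbitrary measure preserving transformations of $(X,\mu)$ and let $f,g\in L^\infty(\mu)$. For all $c>0$ outside a set of Hausdorff dimension zero,
\[\lim_{N\to\infty}\frac1N\sum_{n=1}^Ng(S^nx)\,f\big(T^{[n^c]}x\big)=\E(g|\I(S))(x)\,\E(f|\I(T))(x)\quad\text{for $\mu$-a.e.\ }x.\]
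The same holds with $n^c$ replaced by $c\,a(n)$, for any $a\in\PP$.
\end{corollary}

The main step is an inverse theorem with polynomial bounds, Theorem~\ref{T:inverse}. It says that $f(x+[a_\theta(n)])$ can correlate with a product $u(x,\theta)w(x,n)$ only if $f$ has a large Fourier coefficient at a very low frequency. Both variables are sparse: $\theta$ lies in a set of arbitrarily small positive dimension, and $a_\theta(n)$ may grow like any power of $n$.

The proof is an induction on the size of the iterates. It uses Bergelson's PET induction \cite{Be}, and the degree lowering and dual--difference interchange of Peluse and Prendiville \cite{Pe,PP}. The step which trades short differences for long ones is in the spirit of the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}. The base case is a smoothing inequality of the kind introduced in \cite{Bo88}, and its proof uses linearization on short intervals, as in \cite{CDR}.

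\subsection{The exceptional sets cannot be removed}
Our exceptional sets depend on the systems. So the results above do not decide the Furstenberg--Bergelson--Leibman conjecture for any prescribed transformations and iterates. For arbitrary transformations this dependence is unavoidable, and the exceptional set need be neither countable nor meagre.

\begin{theorem}\label{T:sharp}
\begin{enumerate}[(i)]
\item The conclusion of Theorem~\ref{T:exponents} holds at $(c_1,\ldots,c_d)$ for all systems and couplings if and only if the $c_i$ are distinct, at most one of them is $\ge1$, and none is an integer $\ge2$.
\item Let $a_\theta(t)=t^\theta$, $\theta>1$, or let $a_\theta(t)=\theta a(t)$, $\theta>0$, with $a\in\PP$ and $a(t)/t\to\infty$. There are Bernoulli transformations $S,T$ of one probability space and a bounded function $f$ such that, for a residual set of $\theta$, the averages $\frac1N\sum_{n\le N}f(S^nx)f(T^{[a_\theta(n)]}x)$ diverge at every $x$.
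\end{enumerate}
\end{theorem}

\subsection*{Definitions and notation}
Probability spaces are standard and transformations are invertible. A \emph{coupling} of the $(X_i,\mu_i)$ is a probability measure on $\prod X_i$ with marginals $\mu_i$; no invariance is required. The invariant $\sigma$-algebra of a transformation or flow is denoted by $\I(\cdot)$. We write $e(t)=e^{2\pi it}$, $\T=\R/\Z$ and $\Z_Q=\Z/Q\Z$. A subscripted $\E$ is an average, and $n\sim N$ means $N\le n<2N$. A function is \emph{$1$-bounded} if its modulus is at most $1$.

For $f\colon\Z_Q\to\mathbb C$ let
\[\hat f(\xi)=\E_yf(y)e(-\xi y/Q),\qquad \Delta_hf(y)=f(y)\overline{f(y+h)},\qquad\Delta_{\bh}=\Delta_{h_1}\cdots\Delta_{h_k}.\]
The Gowers norms are given by $\|f\|_{U^k}^{2^k}=\E_{\bh\in\Z_Q^k}\E_y\Delta_\bh f(y)$.

\section{A class of functions of polynomial growth}\label{se:2}

For $D\in\N$, let $\PP_D$ consist of the functions $a\colon[1,\infty)\to\R$ which, for large $t$, are positive, increasing, of class $C^{D+1}$, and satisfy
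\[t^j|a^{(j)}(t)|\ll a(t)\ \ (1\le j\le D+1),\qquad t^j|a^{(j)}(t)|\gg a(t)\ \ (j=1,D),\qquad a(t)\le t^{D+o(1)}.\]
Let $\PP=\bigcup_D\PP_D$. Integrating the bounds for $a'/a$ shows that every $a\in\PP$ satisfies $a(2t)\ll a(t)$, and $a(t)\gg t^\varepsilon$ for some $\varepsilon>0$. The positive members of the sublinear class $\mathcal T$ of \cite{DKS} lie in $\PP_1$.

\begin{lemma}
If $a$ is an eventually positive Hardy field function with $t^\varepsilon\ll a(t)\ll t^C$, then $a\in\PP$.
\end{lemma}

\begin{proof}
We may assume that the Hardy field contains $t$. Put $\rho_j=t^ja^{(j)}/a$. By L'H\^opital's rule, $\rho_1\to c=\lim\log a(t)/\log t\in(0,\infty)$. We have $\rho_{j+1}=t\rho_j'+(\rho_1-j)\rho_j$. If $\rho_j$ has a finite limit, then the limit of $t\rho_j'$, which exists, must be $0$. Hence $\rho_j\to c(c-1)\cdots(c-j+1)$ for every $j$, and $a\in\PP_{\lceil c\rceil}$.
\end{proof}

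\subsection{A common model}\label{ss:model}
Fix $D\in\N$, $A\ge1$ and $\gamma\in(0,1)$. Until the end of \S~\ref{se:3}, constants may depend on these three parameters only. Let $\phi\in C^{D+1}([1,2])$ satisfy
\[|\phi^{(j)}|\le A\quad(0\le j\le D+1),\qquad \phi'\ge1/A,\qquad|\phi^{(D)}|\ge1/A.\]
For $0\le\kappa\le\kappa_0$, where $\kappa_0$ is a small constant, put
\[\phi_\theta(s)=\theta^{1+\kappa\log s}\phi(s),\qquad\theta,s\in[1,2].\]
After rescaling $n\sim N$ to $[1,2]$, dilations correspond to $\kappa=0$ and exponents to $\kappa=1/\log N$; see \S~\ref{se:4}.

For $i\le1$ and $j\le D+1$ we have $\partial_\theta^i\partial_s^j(\phi_\theta-\theta\phi)=O(\kappa)$. Hence $\phi_\theta$ is increasing and, for $i\in\{0,1\}$,
\begin{equation}\label{E:derivatives}
|\partial_\theta^i\partial_s^j\phi_\theta(s)|\ll1\quad(0\le j\le D+1),\qquad|\partial_\theta^i\partial_s^j\phi_\theta(s)|\gg1\quad(j=1,D).
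\end{equation}
Let $\sigma$ be a probability measure on $[1,2]$ with $\sigma(I)\le A|I|^\gamma$, and write $\E_\theta$ for integration against $\sigma$. For $N,Q\in\N$ and $\beta\in[0,1)$ set
\begin{equation}\label{E:b}
b(\theta,n)=[Q\phi_\theta(n/N)+\beta],\qquad n\sim N.
\end{equation}

We use a parameter $\delta\in(0,1/2]$, and write $X\lesssim Y$ or $Y\gtrsim X$ if $X\le\delta^{-C}Y$ for a constant $C$. We will freely apply lemmas with $\delta$ replaced by a fixed power of $\delta$.

\begin{lemma}\label{L:windows}
Let $1\le V\le N^D/\delta$ and put
\[\eta=\frac1{D(D+2)},\qquad H=[\min(V,N)^\eta],\qquad q=\lceil NV^{-1/D}\rceil,\qquad K=V(q/N)^D.\]
Then $1\le K\lesssim1$. Call $\{n+qm:1\le m\le H\}$ a \emph{window} if $N\le n<2N-qH$. The average of a $1$-bounded function over $n\sim N$ differs by $O(1/H)$ from the mean of its averages over the windows. On each window,
\[V\phi_\theta\big((n+qm)/N\big)=p_{\theta,n}(m)+O(K/H),\]
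where $p_{\theta,n}$ is a polynomial of degree $D$ with leading coefficient $K\phi_\theta^{(D)}(n/N)/D!$.
\end{lemma}

\begin{proof}
If $V\le N^D$, then $K\le2^D$. Otherwise $q=1$ and $K\le1/\delta$. Also $q/N\le V^{-1/D}+1/N\le2H^{-D-2}$. So $qH/N\ll1/H$, which gives the claim on averages. The remainder in Taylor's formula is $\ll V(qH/N)^{D+1}=KH^{D+1}q/N\ll K/H$.
\end{proof}

We use this lemma only when $H$ is large, so that windows exist.

\subsection{Exponential sums}
We need Weyl's inequality in the following form (see \cite[Section~4]{GT}). If $p$ is a real polynomial of degree at most $D$, $\ell$ is its coefficient of degree $D$, and $|\E_{1\le m\le H}e(p(m))|\ge\delta$, then $\operatorname{dist}(k\ell,\Z)\lesssim H^{-D}$ for some integer $1\le k\lesssim1$.

\begin{lemma}\label{L:weyl}
Let $1\le V\le N^D/\delta$ and let $w$ be $1$-bounded. If
\[\E_\theta\big|\E_{n\sim N}w(n)e(V\phi_\theta(n/N))\big|\ge\delta,\]
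then $\min(V,N)\lesssim1$.
\end{lemma}

\begin{proof}
Replace the absolute value by a unimodular function of $\theta$ and apply Cauchy--Schwarz in $n$. This gives
\[\E_{\theta,\theta'}\big|\E_{n\sim N}e\big(V(\phi_\theta-\phi_{\theta'})(n/N)\big)\big|\ge\delta^2.\]
Apply Lemma~\ref{L:windows}. Either $H\lesssim1$ and we are done, or there are $n$ and $\theta'$ such that $|\E_me(p_{\theta,n}(m)-p_{\theta',n}(m))|\gtrsim1$ for a set of $\theta$ of measure $\gtrsim1$.

The coefficient $\ell(\theta)$ of degree $D$ in this phase satisfies $|\ell|\lesssim1$ and $|\ell'|\gg1$, by \eqref{E:derivatives}. By Weyl's inequality, the set of such $\theta$ is covered by $\lesssim1$ intervals of length $\lesssim1/H$. Thus $1\lesssim H^{-\gamma}$, and again $H\lesssim1$.
\end{proof}

To remove integer parts we use the following standard approximation. For $|\alpha|\le1/2$ and $\delta\in(0,1/2]$ there are trigonometric polynomials $g_1,g_2$, of degree $\delta^{-O(1)}$ and with coefficients $O(1)$, such that
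\begin{equation}\label{E:floor}
|e(\alpha[t])-e(\alpha t)g_1(t)|\le g_2(t)\quad(t\in\R),\qquad\int_0^1g_2\le\delta/4.
\end{equation}
To see this, make $e(-\alpha\{t\})$ Lipschitz by changing it on a short interval around its jump. Bound the change by a Lipschitz bump function, and approximate both functions by Fej\'er means.

\begin{lemma}\label{L:characters}
Let $Q\le N^D/\delta$, let $\xi$ be an integer with $|\xi|\le Q/2$, and let $w$ be $1$-bounded. If
\[\E_\theta\big|\E_{n\sim N}w(n)e(\xi b(\theta,n)/Q)\big|\ge\delta,\]
then $\min(|\xi|,N)\lesssim1$.
\end{lemma}

\begin{proof}
Assume $\xi\ne0$ and use \eqref{E:floor} with $\alpha=\xi/Q$ and $t=Q\phi_\theta(n/N)+\beta$. Either the term containing $g_1$ contributes at least $\delta/2$, or the average of $g_2(t)$ is at least $\delta/2$.

Expand $g_1$ or $g_2$. The hypothesis of Lemma~\ref{L:weyl} then holds, for a power of $\delta$ and some weight, with $V=|\xi+kQ|$ or with $V=|k|Q$, $k\ne0$. Here $|k|\lesssim1$. In both cases $|\xi|\le V\lesssim N^D$, and the lemma follows.
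\end{proof}

\section{The key inverse theorem}\label{se:3}

We keep the model of \S~\ref{ss:model}, and take $Q$ to be a power of $2$. For $f\colon\Z_Q\to\mathbb C$ define the seminorm
\[\|f\|_{Q,\beta}=\E_{x\in\Z_Q}\max_{|w|\le1}\E_\theta\big|\E_{n\sim N}w(n)f(x+b(\theta,n))\big|.\]
It is the supremum of $|\E_{x,\theta,n}u(x,\theta)w(x,n)f(x+b(\theta,n))|$ over measurable $1$-bounded $u,w$. So if $\K$ is the convex hull of the functions
\begin{equation}\label{E:dual}
y\mapsto\E_{\theta,n}\,u\big(y-b(\theta,n),\theta\big)\,w\big(y-b(\theta,n),n\big),
\end{equation}
then $\|f\|_{Q,\beta}=\sup_{F\in\K}|\E_yf(y)F(y)|$. The set $\K$ is symmetric, and closed under translations and complex conjugation.

\begin{theorem}\label{T:inverse}
There is $C=C(D,A,\gamma)$ with the following property. Let $N\ge\delta^{-C}$, $Q\le N^D/\delta$ and $\beta\in[0,1)$. If $f$ is $1$-bounded and $\|f\|_{Q,\beta}\ge\delta$, then $|\hat f(\xi)|\ge\delta^C$ for some integer $\xi$ with $|\xi|\le\delta^{-C}$.
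\end{theorem}

\subsection{The dense case}\label{ss:dense}
For bounded measurable $G$ on $\T$ let
\[\|G\|_*=\int_\T\sup_{|w|\le1}\E_\theta\Big|\int_1^2w(s)G(x+\phi_\theta(s))\,ds\Big|\,dx.\]
Clearly $\|G\|_*\le\|G\|_{L^1}$.

\begin{lemma}\label{L:smoothing}
There is $c>0$ such that $\|G\|_*\ll\lambda^{-c}$ for every $\lambda\ge1$ and every $1$-bounded trigonometric polynomial $G$ with frequencies in $\lambda\le|\xi|\le4\lambda$.
\end{lemma}

\begin{proof}
We may assume that $\lambda$ is large. By Cauchy--Schwarz,
\begin{equation}\label{E:pair}
\|G\|_*^2\le\E_{\theta,\theta'}\int_\T\Big|\int_1^2G(x+\phi_\theta(s))\overline{G(x+\phi_{\theta'}(s))}\,ds\Big|\,dx.
\end{equation}
Fix $\theta$ and put
\[z(\theta',s)=\phi_{\theta'}(s)-\phi_\theta(s),\qquad g(\theta',s)=\phi_{\theta'}'(s)/\phi_\theta'(s).\]
By \eqref{E:derivatives} we have $|\partial_sz|\gg|\theta'-\theta|$, $|\partial_{\theta'}z|\ll1$ and $|\partial_{\theta'}g|\gg1$. The function $\partial_sg$ vanishes at $\theta'=\theta$ and its $\theta'$-derivative is $O(\kappa)$. So $|\partial_sg|\ll\kappa|\theta'-\theta|$. We claim that
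\begin{equation}\label{E:transversal}
z(\theta_1,s_1)=z(\theta_2,s_2)\quad\Longrightarrow\quad|\theta_1-\theta_2|\ll|g(\theta_1,s_1)-g(\theta_2,s_2)|.
\end{equation}
Indeed, the bounds on $z$ give $|\theta_1-\theta||s_1-s_2|\ll|\theta_1-\theta_2|$. Hence $|g(\theta_1,s_1)-g(\theta_1,s_2)|\ll\kappa|\theta_1-\theta_2|$, while $|g(\theta_1,s_2)-g(\theta_2,s_2)|\gg|\theta_1-\theta_2|$. As $\kappa_0$ is small, \eqref{E:transversal} follows.

Let $\tau=\lambda^{-3/4}$ and $M=\lambda\tau=\lambda^{1/4}$. For real $z,g$ define
\[\mathcal E(z,g)=\int_\T\Big|\frac1\tau\int_0^\tau G(y+h)\overline{G(y+z+gh)}\,dh\Big|^2dy.\]
In the inner integral of \eqref{E:pair}, replace $s$ by $s+h/\phi_\theta'(s)$ and average over $h\in[0,\tau]$. The Jacobian and the endpoints cost $O(\tau)$. Since $\|G'\|_\infty\ll\lambda$, linearizing in $h$ costs $O(\lambda\tau^2)$. So the $x$-integral in \eqref{E:pair} is at most
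\begin{equation}\label{E:linearized}
\int_1^2\mathcal E\big(z(\theta',s),g(\theta',s)\big)^{1/2}ds+O(\lambda^{-1/2}).
\end{equation}

By Parseval's identity on $\T^2$, followed by Plancherel's theorem in $g$,
\[\int_\R\int_\T\mathcal E\,dz\,dg=\sum_{\xi,\xi'}|\hat G(\xi)|^2|\hat G(\xi')|^2\int_\R\Big|\frac1\tau\int_0^\tau e(h(\xi-g\xi'))\,dh\Big|^2dg\le\frac1M.\]
Also $|\partial_g\mathcal E|\ll M$. So, with $r=M^{-1-\gamma}$,
\[\mathcal E(z,g)\le\frac1{2r}\int_{g-r}^{g+r}\mathcal E(z,g')\,dg'+O(M^{-\gamma}).\]
Let $\rho=M^{-\gamma^2/2}$. For $|\theta'-\theta|\ge\rho$ change variables from $s$ to $z$; the Jacobian is $O(1/\rho)$ and $z$ stays bounded. For fixed $z$ and $g'$, the $\theta'$ with $|g-g'|\le r$ lie in an interval of length $O(r)$, by \eqref{E:transversal}. Their measure is therefore $O(r^\gamma)$. Hence
\[\E_{\theta'}\int_1^2\mathcal E\big(z(\theta',s),g(\theta',s)\big)\,ds\ll\rho^\gamma+M^{-\gamma}+\frac{r^{\gamma-1}}{\rho M}=\rho^\gamma+M^{-\gamma}+\rho.\]
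Together with \eqref{E:pair} and \eqref{E:linearized}, this proves the lemma.
\end{proof}

\begin{lemma}\label{L:base}
Theorem~\ref{T:inverse} holds when $Q\le N^{1/2}$.
\end{lemma}

\begin{proof}
Define $G(y)=f([Qy+\beta])$ on $\T$. For $x\in\Z_Q$ and $0\le t\le\varepsilon$ we have
\[G\big((x+t)/Q+\phi_\theta(s)\big)=f\big(x+b(\theta,[Ns])\big),\]
unless $Q\phi_\theta(s)+\beta$ is within $O(\varepsilon+Q/N)$ of an integer. Such $s$ have measure $O(\varepsilon+N^{-1/2})$. Thus $\|G\|_*\ge\varepsilon(\delta-O(\varepsilon+N^{-1/2}))$. Taking $\varepsilon$ to be a small multiple of $\delta$, we get $\|G\|_*\gtrsim1$.

Let $G_\lambda$ be the de la Vall\'ee Poussin mean of $G$ whose multiplier is $1$ for $|\xi|\le\lambda$ and $0$ for $|\xi|\ge2\lambda$. Then $|G_\lambda|\le3$ and $G_\lambda\to G$ in $L^1$. Apply Lemma~\ref{L:smoothing} to the differences $G_{2\lambda}-G_\lambda$ and sum, to get $\|G-G_\lambda\|_*\ll\lambda^{-c}$.

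So $\|G_\lambda\|_{L^1}\gtrsim1$ for some $\lambda\lesssim1$, and hence $|\hat G(\xi)|\gtrsim1$ for some $|\xi|\lesssim1$. Finally, integrating over the steps of $G$ shows that $|\hat G(\xi)|\le|\hat f(\xi)|$.
\end{proof}

\subsection{Two uses of the Cauchy--Schwarz inequality}
Let $\bv=(v_1,\ldots,v_k)$, $k\ge1$, range over a product of finite sets. A \emph{cylinder function} is a product of $1$-bounded functions, each independent of at least one $v_i$. It may depend on further variables. Given $\bv^0,\bv^1$ and $\omega\in\{0,1\}^k$, put $\bv^\omega=(v_1^{\omega_1},\ldots,v_k^{\omega_k})$. Let $\CC$ denote complex conjugation. Applying Cauchy--Schwarz $k$ times gives the box inequality
\begin{equation}\label{E:box}
|\E_\bv\Phi(\bv)g(\bv)|^{2^k}\le\E_{\bv^0,\bv^1}\prod_\omega\CC^{|\omega|}\Phi(\bv^\omega)\qquad\text{for cylinder functions }g.
\end{equation}
When the $v_i$ are shifts and $F$ is $1$-bounded,
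\begin{equation}\label{E:top}
\Delta_\bv F(y)=\CC^kF(y+v_1+\cdots+v_k)\times(\text{a cylinder function}).
\end{equation}

\begin{lemma}\label{L:box}
Let $F\colon\Z_Q\to\mathbb C$, let $\pi_i$ be maps into $\Z_Q$, and let $g(y,\bv)$ be a cylinder function. Put $h_i=\pi_i(v_i^1)-\pi_i(v_i^0)$. Then
\[\Big(\E_\bv\Big|\E_yF\Big(y+\sum_i\pi_i(v_i)\Big)g(y,\bv)\Big|\Big)^{2^{k+1}}\le\E_{\bv^0,\bv^1}|\E_y\Delta_\bh F(y)|^2.\]
\end{lemma}

\begin{proof}
Use Cauchy--Schwarz to square the inner absolute value, and expand it as an average over $y,y'$. Apply \eqref{E:box} for each $y,y'$, and then H\"older's inequality.
\end{proof}

\begin{lemma}\label{L:interchange}
Let $F\in\K$ and let $\psi_\bv\colon\Z_Q\to\mathbb C$ be $1$-bounded. Then
\[\big|\E_\bv\E_y\Delta_\bv F(y)\psi_\bv(y)\big|^{2^k}\le\E_{\bv^0,\bv^1}\|\Psi_{\bv^0,\bv^1}\|_{Q,\beta},\qquad\text{where }\Psi_{\bv^0,\bv^1}=\prod_\omega\CC^{|\omega|}\psi_{\bv^\omega}.\]
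\end{lemma}

\begin{proof}
Write $F=\E_\zeta F_\zeta$. Here $\zeta$ consists of $\theta$, $n$ and the index of the convex combination, and $F_\zeta$ is the product in \eqref{E:dual}. Insert this into the first factor of \eqref{E:top} only. By \eqref{E:box} for fixed $y,\zeta$, and H\"older's inequality, the left side is at most
\[\E_{\bv^0,\bv^1}\E_y\Psi_{\bv^0,\bv^1}(y)\ \E_\zeta\prod_\omega\CC^{k+|\omega|}F_\zeta\Big(y+\sum_iv_i^{\omega_i}\Big).\]
The last average belongs to $\K$: it is obtained by replacing $u$ and $w$ by products of their translates and conjugates.
\end{proof}

\subsection{Control at a short scale}
Given $H\in\N$, $r\ge0$ and $t\ge1$, say that $F$ has property $\mathbf S(r,t)$ if, for some integer $H'$ with $H\le H'\lesssim H$,
\[\E_{\bh\in[-H',H']^r}\|\Delta_\bh F\|_{U^t}^{2^t}\gtrsim1.\]
There are $r$ short differences and $t$ long ones. Every term of this average is nonnegative. So it is enough to check the inequality for $\bh$ drawn from any distribution on $[-H',H']^r$ with point masses $\lesssim H^{-r}$.

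\begin{lemma}\label{L:pet}
Let $f_0,\ldots,f_m$ be $1$-bounded functions on $\Z_Q$, $m\ge1$. Let $p_1,\ldots,p_m$ be real polynomials of degree $D$, with leading coefficients $\ell_j$ satisfying $\delta\le|\ell_j|\le1/\delta$. Let $b_j\colon\Z\to\Z$ satisfy $|b_j-p_j|\le1/\delta$. Suppose that
\begin{equation}\label{E:pet}
\E_{1\le n\le H}\Big|\E_yf_0(y)\prod_{j=1}^mf_j(y+b_j(n))\Big|\ge\delta.
\end{equation}
Then either $H\lesssim1$, or $f_0$ has property $\mathbf S(r,1)$ for some $1\le r\ll1$. Here all constants depend only on $D$ and $m$.
\end{lemma}

\begin{proof}
Assume that $H$ exceeds a large power of $1/\delta$. We induct on $D$. Suppose that the argument of some $f_j$ contains an integer error term, independent of $y$, which takes $\lesssim1$ values. Because of the absolute value in \eqref{E:pet}, we can replace this term by a constant and lose only a power of $\delta$. We call this \emph{freezing} the error.

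\smallskip
\noindent\textbf{The case $D=1$.} Replace $n$ by $n+k_1+\cdots+k_m$ with $1\le k_i\le\delta H/(4m)$, and fix a suitable $n$. The average over $\mathbf k$ is at least $\delta/2$. Shift $y$ by $-\sum_i[\ell_ik_i]$. The argument of $f_j$ becomes
\[y+\Big[p_j(n)+\sum_i(\ell_j-\ell_i)k_i\Big]+O(1/\delta).\]
After freezing the error, this does not depend on $k_j$. Lemma~\ref{L:box} gives $\E|\E_y\Delta_\bh f_0(y)|^2\gtrsim1$, where $h_i=[\ell_ik_i^0]-[\ell_ik_i^1]$. These variables are independent, satisfy $|h_i|\lesssim H$, and have point masses $\lesssim1/H$. So $\mathbf S(m,1)$ holds.

\smallskip
\noindent\textbf{The case $D\ge2$.} We consider systems consisting of $p_0=b_0=0$, attached to $f_0$, of \emph{old} members of degree $D$, and of \emph{new} members of degree $D-1$. We require that the leading coefficients of old and new members be $\gtrsim1$ and $\lesssim1$ in modulus, that $|b_j-p_j|\lesssim1$, and that the average in \eqref{E:pet} be $\gtrsim1$. Initially there are no new members. We will remove all old members, after which the induction hypothesis applies.

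Choose an old member $p_k$, the \emph{pivot}. Let $J$ be the set of $j\ge0$ for which $p_j-p_k$ is not constant. Freeze $b_j-b_k$ for $j\notin J$, and shift $y$ by $-b_k(n)$. Cauchy--Schwarz removes the functions with $j\notin J$. We obtain $\|\E_nv_n\|_2\gtrsim1$, where
\[v_n(y)=w(n)\prod_{j\in J}f_j(y+b_j(n)-b_k(n)),\qquad|w(n)|=1.\]
Let $L$ be a large power of $1/\delta$. By van der Corput's inequality, $\E_n|\langle v_n,v_{n+h}\rangle|\gtrsim1$ for $\gtrsim L$ integers $h\in[1,L]$, with constants independent of $L$. Shifting $y$ back by $b_k(n)$, we obtain \eqref{E:pet}, for a power of $\delta$, for the system
\[p_j(n),\qquad p_j(n+h)-p_k(n+h)+p_k(n)\qquad(j\in J).\]

If $p_j$ is old, its second copy is old with the same leading coefficient. Otherwise let $\ell$ be the coefficient of $n^{D-1}$ in $p_j$. Then the second copy has degree at most $D-1$, and its coefficient of $n^{D-1}$ is $\ell-Dh\ell_k$. This has modulus at least $1$ for all but $\lesssim1$ values of $h$. So for a suitable $h$ the new system has the required form, and it has a new member.

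It remains to bound the number of steps. Let $t_i$ be the number of distinct leading coefficients among those differences $p_j-p_k$, with $p_j$ old, which have degree $i$. After the step, the differences between the old members and $p_k$ are the previous nonconstant differences and their shifts by $h$. So they give the same numbers $t_i$. As the next pivot take an old member for which this difference has minimal degree $i$. Then $t_i$ drops by one, and $t_{i'}$ is unchanged for $i'>i$.

Thus $(t_D,\ldots,t_1)$ decreases lexicographically, while the size of the system at most doubles. By K\H onig's lemma, the number of steps is bounded in terms of $D$ and $m$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:inverse}}
Let $\eta$ be as in Lemma~\ref{L:windows}. We prove the theorem for $Q\le N^{(1+j\eta)/2}$ and all $\beta$ by induction on $j$. Since $Q\le N^{D+1}$, boundedly many steps suffice. The case $j=0$ is Lemma~\ref{L:base}.

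So let $Q>N^{1/2}$, and assume the theorem for all moduli up to $QN^{-\eta/2}$. Throughout, $N$ exceeds a large power of $1/\delta$. We first prove:
\begin{equation}\label{E:claim}
\text{if $F\in\K$ and $\|F\|_2\ge\delta/8$, then $|\hat F(\xi)|\gtrsim1$ for some $|\xi|\lesssim1$.}
\end{equation}

\smallskip
\noindent\textbf{Step 1: short differences.} Since $\bar F\in\K$, we have $\|F\|_{Q,\beta}\ge\|F\|_2^2\gtrsim1$. Cauchy--Schwarz in $(x,n)$ removes the weight $w$ and gives, for some $1$-bounded $u$,
\[\E_{\theta,\theta'}\E_{n\sim N}\Big|\E_xu(x,\theta)\overline{u(x,\theta')}F(x+b(\theta,n))\overline{F(x+b(\theta',n))}\Big|\gtrsim1.\]
By the Frostman condition we can fix $\theta,\theta'$ with $|\theta-\theta'|\gtrsim1$ for which the inner average is $\gtrsim1$. Apply Lemma~\ref{L:windows} with $V=Q$, so that $N^{\eta/2}/2\le H\le Q^{1/3}$, and fix a window on which the average is $\gtrsim1$.

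Substitute $y=x+b(\theta,n+qm)$. Up to errors $\lesssim1$, the other two arguments are $y-p_{\theta,n}(m)$ and $y+p_{\theta',n}(m)-p_{\theta,n}(m)$. By \eqref{E:derivatives}, both leading coefficients are $\gtrsim1$ and $\lesssim1$ in modulus. Lemma~\ref{L:pet} shows that $F$ has property $\mathbf S(r,1)$ for some $1\le r\ll1$.

\smallskip
\noindent\textbf{Step 2: trading a short difference for a long one.} We show that $\mathbf S(r,t)$ implies $\mathbf S(r-1,t+1)$ for $r,t\ge1$. Let $\bv$ range over $[-H',H']^{r-1}\times\Z_Q^t$, and let $B$ be a power of $2$ in $[2H',4H']$. Then $B\ge N^{\eta/2}$, and $B$ divides $Q$.

If $z,z'$ are uniform in $\{0,\ldots,B-1\}$, then $z-z'$ takes each value in $[-H',H']$ with probability at least $1/(2B)$. By positivity we may use $z-z'$ as the last short difference, and so
\[\E_\bv\E_y\big|\E_{0\le z<B}\Delta_\bv F(y+z)\big|^2\gtrsim1.\]
Let $P$ be the orthogonal projection onto functions of $[y/B]$. Fix a suitable residue of $y$ modulo $B$. After translating $F$, which affects neither $\K$ nor the properties $\mathbf S$, we have $\E_\bv\|P\Delta_\bv F\|_2^2\gtrsim1$. Lemma~\ref{L:interchange} with $\psi_\bv=\overline{P\Delta_\bv F}$ gives
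\[\|\Psi_{\bv^0,\bv^1}\|_{Q,\beta}\gtrsim1\quad\text{for a proportion $\gtrsim1$ of the pairs }(\bv^0,\bv^1).\]

Each $\Psi=\Psi_{\bv^0,\bv^1}$ has the form $\Psi(y)=\Psi'([y/B])$, with $\Psi'$ a $1$-bounded function on $\Z_{Q/B}$. For $x=Bx'+z$ with $0\le z<B$ we have the exact identity
\[\Big[\frac{x+b(\theta,n)}B\Big]=x'+\Big[\frac QB\phi_\theta(n/N)+\frac{z+\beta}B\Big].\]
Therefore
\[\|\Psi\|_{Q,\beta}=\E_{0\le z<B}\|\Psi'\|_{Q/B,\,(z+\beta)/B}.\]
The induction hypothesis applies to the modulus $Q/B$. For each of the above pairs it gives an integer $|\xi|\lesssim1$ with $|\widehat{\Psi'}(\xi)|\gtrsim1$.

By the pigeonhole principle we can fix $\xi$ and $\bv^1$. Write $\bv=\bv^0$. Each factor of $\Psi$ with $\omega\ne0$ is independent of some coordinate of $\bv$. Hence
\[\E_\bv|\E_y\psi_\bv(y)g(y,\bv)|\gtrsim1\]
for a cylinder function $g$ which depends on $y$ only through $[y/B]$. Because of this last property we may replace $\psi_\bv$ by $\overline{\Delta_\bv F}$. By \eqref{E:top} and Lemma~\ref{L:box},
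\[\E_{\bv^0,\bv^1}|\E_y\Delta_{\bv^1-\bv^0}F(y)|^2\gtrsim1.\]
This gives $\mathbf S(r-1,t+1)$. After $r$ applications we reach $\|F\|_{U^{r+1}}\gtrsim1$.

\smallskip
\noindent\textbf{Step 3: lowering the degree.} We show that $\|F\|_{U^{k+2}}\gtrsim1$ implies $\|F\|_{U^{k+1}}\gtrsim1$ for $k\ge1$. Recall that $\|g\|_{U^2}^4\le\max|\hat g|^2$ for $1$-bounded $g$. So for a proportion $\gtrsim1$ of $\bv\in\Z_Q^k$ there is a unimodular multiple $\psi_\bv$ of a character with $\E_y\Delta_\bv F(y)\psi_\bv(y)\gtrsim1$. Put $\psi_\bv=0$ for the other $\bv$.

By Lemmas~\ref{L:interchange} and \ref{L:characters}, for a proportion $\gtrsim1$ of pairs, $\Psi_{\bv^0,\bv^1}$ is a unimodular multiple of $e(\xi y/Q)$ with $|\xi|\lesssim1$. Fix $\xi$ and $\bv^1$ as before. Then, for a proportion $\gtrsim1$ of $\bv=\bv^0$, the function $\psi_\bv$ is nonzero and is a unimodular multiple of the cylinder function
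\[g(y,\bv)=e(\xi y/Q)\prod_{\omega\ne0}\CC^{|\omega|+1}\psi_{\bv^\omega}(y).\]
So $\E_\bv|\E_y\Delta_\bv F(y)g(y,\bv)|\gtrsim1$. By \eqref{E:top} and Lemma~\ref{L:box}, $\|F\|_{U^{k+1}}\gtrsim1$.

Iterating, we get $\|F\|_{U^2}\gtrsim1$. Thus $|\hat F(\xi)|\gtrsim1$ for some $|\xi|\le Q/2$. As $F\in\K$, the character $e(-\xi y/Q)$ has seminorm $\gtrsim1$, and Lemma~\ref{L:characters} gives $|\xi|\lesssim1$. This proves \eqref{E:claim}.

\smallskip
\noindent\textbf{Step 4: conclusion.} Choose $F_0\in\K$ with $|\E_yfF_0|\ge\delta/2$. For an integer $M\le Q/2$, let $\Pi$ be the Fej\'er operator on $\Z_Q$, with multiplier $\max(0,1-|\xi|/M)$ for $|\xi|\le Q/2$. It is a convex combination of translations. So $F=(F_0-\Pi F_0)/2$ lies in $\K$, and $|\hat F(\xi)|\le|\xi|/M$.

Take $M=\lceil\delta^{-C'}\rceil$ with $C'$ large. Then $F$ violates the conclusion of \eqref{E:claim}, so $\|F\|_2<\delta/8$. Hence $|\E_yf\,\Pi F_0|\ge\delta/4$, and $|\hat f(\xi)|\ge\delta/(8M)$ for some $|\xi|<M$. \qed

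\section{Single pointwise averages}\label{se:4}

\begin{proof}[Proof of Theorem~\ref{T:single}]
Assume $|f|\le1$, and let $N=2^k$ with $k$ large. Summing over dyadic blocks, we see that it suffices to prove
\begin{equation}\label{E:goal}
\max_{N<N'\le2N}\frac1N\Big|\sum_{N\le n<N'}w_nf\big(T^{[a_\theta(n)]}x\big)\Big|\longrightarrow0\qquad(k\to\infty).
\end{equation}

\noindent\textbf{Reduction to the model.} The measure $\sigma$ has no atoms, and we may treat countably many intervals of parameters separately.

For dilations we may therefore assume, after multiplying $a$ by a constant, that $\sigma$ is supported on $[1,2]$. Take $\kappa=0$ and $\phi(s)=a(Ns)/Q$, where $Q$ is the least power of $2$ above $8a(2N)$. In this case we call $[1,2]$ the only \emph{piece}.

For exponents we may assume that $\sigma$ is supported on a compact interval $J\subset(D-1,D)$. Cover $J$ by $O(k)$ pieces $[c_0,c_0+1/k]$ with $c_0\in J$. On a piece use the parameter $\vartheta=N^{\theta-c_0}\in[1,2]$. With $\kappa=1/\log N$ we have
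\[(Ns)^\theta=\vartheta^{1+\kappa\log s}(Ns)^{c_0}.\]
Take $\phi(s)=(Ns)^{c_0}/Q$, where $Q$ is the least power of $2$ above $8(2N)^{c_0}$. The map $\theta\mapsto\vartheta$ expands distances, so it preserves the Frostman bound. We add a multiple of Lebesgue measure to the image of $\sigma$ to make it a probability measure.

In both cases, on each piece $[a_\theta(n)]$ has the form \eqref{E:b} with $\beta=0$, and $D,A,\gamma$ depend neither on $k$ nor on the piece. Moreover,
\[0\le[a_\theta(n)]\le Q/2,\qquad N^{2\varepsilon}\le Q\le N^{D+o(1)}\]
for a fixed $\varepsilon\in(0,1/4)$. Put $L=\lceil QN^{-\varepsilon}\rceil$ and split
\[f=f_L+g,\qquad f_L=\E_{1\le r\le L}f\circ T^r.\]

\noindent\textbf{The term $g$.} Define $g_x(y)=g(T^yx)/2$ for $0\le y<Q$, viewed as a function on $\Z_Q$. It is $1$-bounded, and
\[|\hat g_x(\xi)|\ll(1+|\xi|)L/Q\ll(1+|\xi|)N^{-\varepsilon}.\]
Apply Theorem~\ref{T:inverse} with $\delta=N^{-c}$, where $c=\varepsilon/(3C)$. Its conclusion fails for large $N$, so $\|g_x\|_{Q,0}<N^{-c}$ for every $x$.

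For a piece $I$ let
\[M_I(x)=\max_{|w|\le1}\int_I\big|\E_{n\sim N}w(n)g(T^{[a_\theta(n)]}x)\big|\,d\sigma(\theta).\]
For $0\le y<Q/2$ we have $y+[a_\theta(n)]<Q$. Hence $\E_{0\le y<Q/2}M_I(T^yx)\le4\|g_x\|_{Q,0}$, and so $\int M_I\,d\mu\le4N^{-c}$. If $M_k$ denotes the sum of the $M_I$ over all pieces, then $\sum_kk^2M_k(x)<\infty$ for a.e.\ $x$.

Fix such an $x$ and an admissible $(w_n)$. Since $|w_n|\ll k$ for $n\sim N$,
\[\sum_k\sum_{j=1}^k\int\frac1N\Big|\sum_{N\le n<N+jN/k}w_ng(T^{[a_\theta(n)]}x)\Big|\,d\sigma(\theta)\ll\sum_kk^2M_k(x)<\infty.\]
By admissibility, an interval of length $N/k$ contributes $O(1/k)$ to these averages. So \eqref{E:goal} holds with $g$ in place of $f$, for $\sigma$-a.e.\ $\theta$.

\smallskip
\noindent\textbf{The term $f_L$.} Let $F_m=\sup_{l\ge m}|f_l|$. By Birkhoff's theorem, $F_m$ decreases to $0$ a.e. Put $L'=\lceil L/k\rceil$. Once $L\ge m$ we have, for every $y$,
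\[|f_L(T^yx)|\le\E_{1\le r\le L'}F_m(T^{y+r}x)+O(1/k).\]
For a given integer $y$, the $n\sim N$ with $y-L'\le[a_\theta(n)]<y$ lie in an interval of length $O(NL'/Q)$. As $NL'/Q\ge\sqrt N$, their total weight is $O(NL'/Q)$. Therefore, uniformly in $\theta$,
\[\frac1N\sum_{n\sim N}|w_n|\,\big|f_L(T^{[a_\theta(n)]}x)\big|\ll\frac1k+\frac1Q\sum_{y=1}^QF_m(T^yx).\]
Outside a null set of $x$, which does not depend on $(w_n)$, the right side tends to $\E(F_m|\I(T))(x)$. This in turn tends to $0$ as $m\to\infty$, which completes the proof of \eqref{E:goal}.
\end{proof}

\section{Proof of main results}\label{se:5}

We use two known results on single averages.
\begin{enumerate}[(a)]
\item For non-integer $c>0$ and bounded $f$, the averages $\frac1N\sum_{n\le N}f(T^{[n^c]}x)$ converge a.e.\ to $\E(f|\I(T))$ \cite{BKQW}.
\item For $p\in\Z[t]$, the maximal operator $f\mapsto\sup_N\frac1N\sum_{n\le N}|f\circ T^{p(n)}|$ is bounded on $L^2$ \cite{Bo89}.
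\end{enumerate}

\begin{proof}[Proof of Theorems~\ref{T:exponents} and \ref{T:dilations}]
Let $(a_{i,\theta})$, $1\le i\le d$, be any families, and fix bounded Borel functions $f_i$. Put
\[f_i^*=\E(f_i|\I(T_i))(x_i),\qquad u_i(n)=f_i\big(T_i^{[a_{i,\theta_i}(n)]}x_i\big).\]
Let $E$ be the set of $(\theta_1,\ldots,\theta_d)$ for which convergence to $\prod f_i^*$ fails on a set of positive $\nu$-measure. By Fubini's theorem $E$ is Borel.

Given Frostman measures $\sigma_i$, let $X_i'$ be the set provided by Theorem~\ref{T:single} for $f_i-\E(f_i|\I(T_i))$ and $\sigma_i$. Then $\nu(\prod X_i')=1$. Fix a point of this product and write
\[\prod_iu_i(n)-\prod_if_i^*=\sum_i\Big(\prod_{j<i}f_j^*\prod_{j>i}u_j(n)\Big)\big(u_i(n)-f_i^*\big).\]
The weight in the $i$-th term is bounded and does not depend on $\theta_i$. So, for every choice of the other parameters, the averages of this term tend to $0$ for $\sigma_i$-a.e.\ $\theta_i$. By Fubini's theorem, $(\sigma_1\times\cdots\times\sigma_d)(E)=0$. This proves Theorem~\ref{T:dilations}, and Theorem~\ref{T:exponents} for fixed functions.

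For the primes, multiply each weight by $\log n$ when $n$ is prime and by $0$ otherwise. The result is admissible by the Brun--Titchmarsh inequality, and the prime number theorem removes the logarithm.

Finally, in Theorem~\ref{T:exponents} let each $f_i$ range over a countable $L^1$-dense subset of the unit ball of $L^\infty(\mu_i)$. Let $E$ be the union of the resulting thin sets and of the hyperplanes $c_i\in\N$. By (a), for exponents outside $E$, replacing $1$-bounded functions $f_i$ by $1$-bounded functions $\tilde f_i$ changes the averages asymptotically by at most $\sum_i\E(|f_i-\tilde f_i|\,|\,\I(T_i))(x_i)$. The conclusion therefore extends to all bounded functions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:flows}]
Reversing flows if necessary, we may assume that the $p_i$ have positive leading coefficients. The functions which are Lipschitz along the flow $U_i$ contain a countable $L^2$-dense subset of the unit ball of $L^\infty(\mu)$. By (b), it suffices to treat $f_i$ from these subsets.

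For $m\in\N$, apply Theorem~\ref{T:dilations} to the transformations $U_i^{1/m}$ and the functions $a_i=mp_i$. Replacing the time $[m\theta_ip_i(n)]/m$ by $\theta_ip_i(n)$ changes $f_i$ by $O(1/m)$. By Birkhoff's theorem, $\E(f_i|\I(U_i^{1/m}))$ is also within $O(1/m)$ of $\E(f_i|\I(U_i))$. Take the union of the thin sets over all $m$ and all the chosen functions, and let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:two}]
Apply Theorem~\ref{T:single} to $f-\E(f|\I(T))$ with $w_n=g(S^nx)$, and Birkhoff's theorem to $g$. By Fubini's theorem the exceptional set is a Borel set which is null for every Frostman measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
\textbf{Part (ii).} We adapt the construction of \cite[Section~4]{FLW}. Let $T$ be the shift on $\{-1,1\}^\Z$ with the uniform product measure, and let $f(x)=x_0$. Choose parameters $\theta_k$ such that both $(\theta_{2k})$ and $(\theta_{2k+1})$ are dense.

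Since $a_{\theta_k}'(t)\to\infty$, we can choose $N_k$ growing so fast that the following hold. The intervals $I_k=(N_k/k,N_k]$ are disjoint, and the maps $n\mapsto[a_{\theta_k}(n)]$ are injective on $I_k$, with disjoint ranges in $\N$. Extend these maps to a permutation $\pi$ of $\Z$ which fixes $0$. Put $\epsilon_n=(-1)^k$ on $I_k$ and $\epsilon_n=1$ elsewhere. The map $(\Phi x)_n=\epsilon_nx_{\pi(n)}$ preserves the measure. With $S=\Phi^{-1}T\Phi$ we have $f(S^nx)=\epsilon_nx_{\pi(n)}$, so
\[f(S^nx)f\big(T^{[a_\theta(n)]}x\big)=(-1)^k\qquad(n\in I_k)\]
when $\theta=\theta_k$. By right continuity of the integer part, this also holds on an open interval $J_k$ with left endpoint $\theta_k$. The parameters which lie in $J_k$ for infinitely many even $k$ and infinitely many odd $k$ form a residual set, and there the averages diverge.

\smallskip
\noindent\textbf{Part (i), necessity.} If $c_i=c_j$, use $T$ and $f$ in both places with the diagonal coupling; the product is then $1$. If $c_i,c_j\ge1$, both sequences are injective, and the construction above applies with $\pi([n^{c_i}])=[n^{c_j}]$ and $\epsilon_{[n^{c_i}]}=(-1)^k$ for $n\in I_k$. If $c_i\ge2$ is an integer, then $n^{c_i}\not\equiv2\pmod4$, and the rotation on $\Z_4$ is a counterexample.

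\smallskip
\noindent\textbf{Part (i), sufficiency.} Let $c_1>\cdots>c_d$. The case $c_1\le1$ is \cite[Theorems~1.1 and~1.2]{DKS}. So let $c=c_1>1$ be a non-integer; by (a) we may assume $d\ge2$. Put $w_n=\prod_{i\ge2}f_i(T_i^{[n^{c_i}]}x_i)$. Its averages have the expected limit by \cite{DKS}. By (a) and density, it remains to show that the averages of $w_nf(T_1^{[n^c]}x_1)$ tend to $0$ a.e.\ when $f=g-g\circ T_1$ with $g$ bounded.

Let $H=[N^\varepsilon]$, where $\varepsilon>0$ is small in terms of $c$ and $1-c_2$. The sequence $w_n$ changes value $O(N^{c_2})$ times on $[N,2N)$. By the Borel--Cantelli lemma along $N=2^k$, it therefore suffices to prove that
\begin{equation}\label{E:short}
\E_{n\sim N}\big\|\E_{1\le h\le H}f\circ T_1^{[(n+h)^c]}\big\|_2^2\ll N^{-\varepsilon'}\quad\text{for some }\varepsilon'>0.
\end{equation}
Let $N^{-\varepsilon}\le|\lambda|\le N^\varepsilon$ and $h\ne h'$. On $[N,2N]$, the $j$-th derivative of $\lambda((t+h)^c-(t+h')^c)$ has size $VN^{-j}$ for every $j\ge1$, where $N^{(c-1)/2}\le V\le N^c$. Van der Corput's derivative estimates \cite[Chapter~2]{GK} give a power saving for the corresponding exponential sum. Expanding the square, we get a power saving for $\E_{n\sim N}|\E_he(\lambda(n+h)^c)|^2$.

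By \eqref{E:floor}, with $\delta$ a small negative power of $N$, we also get a power saving for $\E_{n\sim N}|\E_he(\alpha[(n+h)^c])|^2$, uniformly for $N^{-\varepsilon}\le|\alpha|\le1/2$. The spectral measure of $f$ gives mass $O(N^{-2\varepsilon})$ to $|\alpha|<N^{-\varepsilon}$. So \eqref{E:short} follows from the spectral theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} V.~Bergelson. Weakly mixing PET. \emph{Ergodic Theory Dynam. Systems} \textbf{7} (1987), 337--349.

\bibitem{BL} V.~Bergelson and A.~Leibman. A nilpotent Roth theorem. \emph{Invent. Math.} \textbf{147} (2002), 429--470.

\bibitem{BKQW} M.~Boshernitzan, G.~Kolesnik, A.~Quas and M.~Wierdl. Ergodic averaging sequences. \emph{J. Anal. Math.} \textbf{95} (2005), 63--103.

\bibitem{Bo88} J.~Bourgain. A nonlinear version of Roth's theorem for sets of positive density in the real line. \emph{J. Anal. Math.} \textbf{50} (1988), 169--181.

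\bibitem{Bo89} J.~Bourgain. Pointwise ergodic theorems for arithmetic sets. \emph{Publ. Math. IH\'ES} \textbf{69} (1989), 5--45.

\bibitem{Bo90} J.~Bourgain. Double recurrence and almost sure convergence. \emph{J. Reine Angew. Math.} \textbf{404} (1990), 140--161.

\bibitem{CDR} M.~Christ, P.~Durcik and J.~Roos. Trilinear smoothing inequalities and a variant of the triangular Hilbert transform. \emph{Adv. Math.} \textbf{390} (2021), 107863.

\bibitem{DKS} S.~Donoso, A.~Koutsogiannis and W.~Sun. Pointwise multiple averages for sublinear functions. arXiv:1711.01513.

\bibitem{F10} N.~Frantzikinakis. Multiple recurrence and convergence for Hardy sequences of polynomial growth. \emph{J. Anal. Math.} \textbf{112} (2010), 79--135.

\bibitem{F23} N.~Frantzikinakis. Joint ergodicity of sequences. \emph{Adv. Math.} \textbf{417} (2023), 108918.

\bibitem{FH} N.~Frantzikinakis and B.~Host. Multiple recurrence and convergence without commutativity. arXiv:2111.01518.

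\bibitem{FK} N.~Frantzikinakis and B.~Kuca. Joint ergodicity for commuting transformations and applications to multiple recurrence. \emph{Invent. Math.} \textbf{239} (2025), 621--706.

\bibitem{FLW} N.~Frantzikinakis, E.~Lesigne and M.~Wierdl. Random sequences and pointwise convergence of multiple ergodic averages. \emph{Indiana Univ. Math. J.} \textbf{61} (2012), 585--617.

\bibitem{Fu} H.~Furstenberg. Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions. \emph{J. Anal. Math.} \textbf{31} (1977), 204--256.

\bibitem{GK} S.~W.~Graham and G.~Kolesnik. \emph{Van der Corput's method of exponential sums.} Cambridge University Press, 1991.

\bibitem{GT} B.~Green and T.~Tao. The quantitative behaviour of polynomial orbits on nilmanifolds. \emph{Ann. of Math.} \textbf{175} (2012), 465--540.

\bibitem{HK} B.~Host and B.~Kra. Nonconventional ergodic averages and nilmanifolds. \emph{Ann. of Math.} \textbf{161} (2005), 397--488.

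\bibitem{KS} Z.~Kosloff and S.~Sanadhya. Multidimensional local limit theorem in deterministic systems and an application to non-convergence of polynomial multiple averages. arXiv:2409.05087.

\bibitem{KMPWW} D.~Kosz, M.~Mirek, S.~Peluse, R.~Wan and J.~Wright. The multilinear circle method and a question of Bergelson. arXiv:2411.09478.

\bibitem{KKS} A.~Koutsogiannis, B.~Kuca and W.~Sun. Structure of 2-step nilpotent ergodic averages for distinct-degree polynomials. arXiv:2607.29368.

\bibitem{KMT} B.~Krause, M.~Mirek and T.~Tao. Pointwise ergodic theorems for non-conventional bilinear polynomial averages. \emph{Ann. of Math.} \textbf{195} (2022), 997--1109.

\bibitem{Ma} P.~Mattila. \emph{Geometry of sets and measures in Euclidean spaces.} Cambridge University Press, 1995.

\bibitem{OAI} OpenAI. Pointwise multiple ergodic averages for mixing transformations. Preprint, 2026, \texttt{github.com/openai/math}.

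\bibitem{Pe} S.~Peluse. On the polynomial Szemer\'edi theorem in finite fields. \emph{Duke Math. J.} \textbf{168} (2019), 749--774.

\bibitem{PP} S.~Peluse and S.~Prendiville. Quantitative bounds in the nonlinear Roth theorem. \emph{Invent. Math.} \textbf{238} (2024), 865--903.

\bibitem{PS} C.~Pugh and M.~Shub. Ergodic elements of ergodic actions. \emph{Compositio Math.} \textbf{23} (1971), 115--122.

\bibitem{Tao} T.~Tao. Norm convergence of multiple ergodic averages for commuting transformations. \emph{Ergodic Theory Dynam. Systems} \textbf{28} (2008), 657--688.

\bibitem{Wa} M.~Walsh. Norm convergence of nilpotent ergodic averages. \emph{Ann. of Math.} \textbf{175} (2012), 1667--1688.

\end{thebibliography}
\end{document}
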